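\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\NL}{\mathsf{NL}}
\newcommand{\UL}{\mathsf{UL}}
\newcommand{\SPL}{\mathsf{SPL}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\opt}{opt}

\title{\bf\LARGE On the Randomness Needed for Min-uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a version of the Isolation Lemma for bipartite matching that
uses an optimal number of random bits.
\begin{itemize}
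\item[-] From $O(\log m)$ random bits we compute, in logspace, weights
  of polylogarithmic bit length. With high probability they make the
  minimum weight perfect matching unique in any given bipartite graph
  with $m$ edges. This yields an explicit isolating family of
  polynomial size. The family of Fenner, Gurjar and Thierauf has size
  $m^{O(\log m)}$, with shorter weights than ours.
\item[-] The same weights work for flows, for common bases of two
  matroids, and for all $0/1$ polytopes with totally unimodular faces.
\item[-] The number of random bits is optimal up to a constant factor,
  even if weights of $m^{1-\epsilon}$ bits are allowed.
\end{itemize}
\end{abstract}

\section{Introduction}

The subject of this paper is the cost of {\em min-uniqueness}. How much
randomness is needed to choose short weights under which a
combinatorial problem has exactly one optimal solution? By the
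Isolation Lemma of Mulmuley, Vazirani and Vazirani \cite{MVV87},
independent random weights achieve this for every family of subsets of
an $m$-element set. Chari, Rohatgi and Srinivasan \cite{CRS95} reduced
the randomness to $O(\log Z+\log m)$ bits for a family of $Z$ sets, and
showed that this is optimal for general families. Any further saving has
to exploit the structure of the problem.

For paths in directed graphs the question is now settled. Reinhardt and
Allender \cite{RA00} used min-uniqueness to make logspace
nondeterminism unambiguous in the non-uniform setting. Pavan, Tewari
and Vinodchandran \cite{PTV10} proved that $\NL=\UL$ is equivalent to
the existence of a polynomially bounded, $\UL$-computable min-unique
weighting. Van Melkebeek and Prakriya \cite{vMP19} obtained
min-uniqueness from $O(\log^{3/2} m)$ random bits. Recently Hoza
\cite{Hoza26b} brought this down to $O(\log m)$ bits, with polynomially
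bounded weights, and so proved $\NL=\UL$. Pavan and Vinodchandran
\cite{PV26} extended his method to $\mathsf{LogCFL}$.

The next case is perfect matching. Allender, Reinhardt and Zhou
\cite{ARZ99} used isolation to place it in a non-uniform version of
$\SPL$, the gap analog of $\UL$. Fenner, Gurjar and Thierauf
\cite{FGT16} isolated a perfect matching in a bipartite graph with
$O(\log^2 m)$ random bits and weights of $O(\log^2 m)$ bits. The same
bounds were then obtained for matroid intersection \cite{GT17} and for
polytopes with totally unimodular faces \cite{GTV21}. Svensson and
Tarnawski \cite{ST17} handled general graphs with larger
polylogarithmic bounds. Chatterjee, Ghosh, Gurjar, Raj and Thierauf
have now shown that bipartite matching is in $\NC$ \cite{CGGRT26,KS26}.
Their algorithm rests on subspace designs and does not supply an
isolating family of weights.

A full derandomization asks for two things: a family containing only
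polynomially many weight functions, and weights of $O(\log m)$ bits. To
our knowledge, no explicit family of polynomial size was known for
bipartite matching even with weights of polylogarithmic length. We
construct one.

\subsection*{Our Results}

\subsubsection*{Min-uniqueness from a logarithmic seed}

Our generator is {\em oblivious}. It reads $m$ and its seed, and never
sees the graph.

\vspace{2mm}
\noindent{\em Result 1}. Fix $c,\delta>0$. There is a logspace generator
that maps $O(\log m)$ random bits to $m$ weights of
$O(\log^{4+\delta}m)$ bits each, with the following property. Every
bipartite graph with $m$ edges that has a perfect matching has, with
probability at least $1-m^{-c}$, a unique one of minimum weight.
\vspace{2mm}

This meets the first requirement and falls short of the second. Our
weights are quasipolynomially large, and longer than those of
\cite{FGT16}. In particular, the result does not place matching in
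$\SPL$.

\subsubsection*{A general criterion}

The proof uses only one property of matchings. View the linear space
parallel to a face of a polytope as an error-correcting code over the
reals. We call the polytope {\em tame} if no code with both large rate
and large distance can be obtained from these spaces by shortening and
puncturing. The generator works for every tame polytope.

\vspace{2mm}
\noindent{\em Result 2}. The generator of Result 1 also isolates a $0/1$
flow in a network, a common base of two arbitrary matroids, a fractional
perfect matching in an arbitrary graph, and a vertex of any $0/1$
polytope with totally unimodular faces.
\vspace{2mm}

We do not obtain the result for integral perfect matchings in
non-bipartite graphs.

\subsubsection*{A logarithmic seed is necessary}

\noindent{\em Result 3}. An oblivious generator for $0/1$ polytopes with
totally unimodular faces, with weights of at most $m^{1-\epsilon}$ bits,
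needs $\Omega(\log m)$ random bits.
\vspace{2mm}

As in \cite{FGT16}, we pass to smaller and smaller faces in rounds.
There, each round hashes a new collection of cycles and pays
$\Theta(\log m)$ random bits for it. Here each element has a counter,
and the {\em top} of a cycle consists of its elements with the largest
counter. In each round, deterministic weights remove all cycles with a
small top. A sparse random set of counters is then increased, at a cost
of $O(\log\log m)$ bits. A surviving cycle has a large top, so its
largest counter rises in nearly every round. But no single counter rises
that often, so the cycle cannot survive for long. There are too many
cycles for a union bound, and we track the dimensions of certain
subspaces instead.

Several ingredients are borrowed. Subsampling to reduce a large set to a
small one goes back to \cite{VV86,NN93}. Lemma~\ref{iso} is a form of
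the radial isotropic position of Barthe and Forster \cite{Bar98,For02}.
The second moment calculation in Lemma~\ref{sample} is in the spirit of
sparsification with limited independence \cite{DMVZ20}.

\section{Polytopes and Weights}

Let $E=\{1,\dots,m\}$ with $m\ge2$. Logarithms are to base $2$, and
polytopes are nonempty. A weight function $w$ on $E$ gives a point
$x\in\RR^E$ the weight $w\cdot x$. For a face $F$ of a polytope, let
\[
L(F)=\mathrm{span}\{x-y : x,y\in F\}.
\]
Thus $F$ is a vertex exactly when $L(F)=0$. If $F'$ is the set of
minimizers of $w$ on $F$, then $F'$ is a face and
\begin{equation}\label{eq:face}
L(F')\subseteq L(F)\cap w^{\perp}.
\end{equation}

\begin{definition} ({\bf Isolation})
Let $w_1,\dots,w_n$ be weight functions and $P$ a polytope. Minimize
$w_1$ on $P$, then $w_2$ on the resulting face, and so on. The list
{\em isolates} $P$ if the last face is a vertex.
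\end{definition}

\begin{definition} ({\bf Minors and distance})
For a subspace $L\subseteq\RR^E$ and sets $U\subseteq V\subseteq E$, the
space
\[
L[V,U]=\{z|_U : z\in L,\ \supp z\subseteq V\}\subseteq\RR^U
\]
is a {\em minor} of $L$. The {\em distance} $\dist W$ of a nonzero
subspace $W$ is the least support size of a nonzero vector in $W$.
\end{definition}

If $U'\subseteq U$, then the vectors of $L[V,U]$ supported in $U'$,
viewed in $\RR^{U'}$, form the space $L[V\setminus(U\setminus U'),U']$.
This is again a minor of $L$.

\begin{definition} ({\bf Tame polytopes})
A polytope $P\subseteq\RR^E$ is {\em $b$-tame} if, for every face $F$
and every nonzero minor $W\subseteq\RR^U$ of $L(F)$,
\[
\dim W\cdot\dist W\le b\,|U|.
\]
\end{definition}

Section~\ref{sec:tame} shows that the polytopes in Results 1 and 2 are
$O(\log m)$-tame.

\section{A Logarithmic Seed Is Sufficient}

We first show that a sparse and only weakly random set of coordinates
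nearly determines the vectors of a well spread subspace. We then build
the generator from such sets. Throughout, $K\ge16$ is a power of two and
$R=2K^2$.

\subsection*{Sampling coordinates}

\begin{definition} ({\bf Samples})
A random set $S\subseteq E$ is a {\em $K$-sample} if, for all distinct
$e,f\in E$,
\[
\Pr[e\in S]=\frac1K
\qquad\text{and}\qquad
\Pr[e,f\in S]\le\frac1{K^2}\Big(1+\frac1{2K}\Big).
\]
\end{definition}

\begin{lemma}\label{hash}
A $K$-sample can be generated from $O(\log K+\log\log m)$ random bits.
Given these bits, membership can be decided in space $O(\log K+\log m)$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil\log(m+1)\rceil$, and let $q$ be the least power of two
with $q\ge 2K^2\ell$. Let $p_e\in\FF_q[X]$ be the polynomial whose
coefficients are the $\ell$ bits of $e$. Fix a set $Z\subseteq\FF_q$ of
size $q/K$. Choose $\alpha,\beta,r\in\FF_q$ independently and uniformly,
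and put
\[
S=\{e : \alpha\,p_e(r)+\beta\in Z\}.
\]
Each $e$ lies in $S$ with probability $1/K$. For $e\ne f$, the
probability that $p_e(r)=p_f(r)$ is at most $\ell/q$. For every other
$r$, the events $e\in S$ and $f\in S$ are independent. Hence
$\Pr[e,f\in S]\le 1/K^2+\ell/(qK)\le 1/K^2+1/(2K^3)$. The field can be
constructed by exhaustive search in space $O(\log q)$.
\end{proof}

We need the base packing theorem of Edmonds in the following form.

\begin{theorem}[\cite{Edm65}]\label{packing}
Let the vectors $(v_e)_{e\in U}$ span $\RR^d$. Then $U$ contains $R$
disjoint sets, each indexing a basis, if and only if
$|U\setminus A|\ge R\,(d-\rank\{v_e:e\in A\})$ for every $A\subseteq U$.
\end{theorem}

For symmetric matrices, $X\preceq Y$ means that $Y-X$ is positive
semidefinite. We write $\|X\|_F$ for the Frobenius norm.

\begin{lemma}\label{iso}
Let $(v_e)_{e\in B}$ be a disjoint union of $R$ bases of $\RR^d$, and
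let $\gamma>0$. There is an invertible matrix $Q$ such that the unit
vectors $u_e=Qv_e/\|Qv_e\|$ satisfy
\[
M:=\frac1R\sum_{e\in B}u_eu_e^{\sf T}\preceq(1+\gamma)I.
\]
\end{lemma}

\begin{proof}
On real matrices of determinant $1$, define
$f(Q)=\frac1R\sum_{e\in B}\ln\|Qv_e\|^2$. Hadamard's inequality, applied
to each of the $R$ bases, shows that $f$ has a finite infimum $f^*$. So
for $\eta>0$ the function $f(Q)+\eta\|Q\|_F^2$ has a minimizer $Q_\eta$.
For every $Q$ of determinant $1$,
\[
\eta\|Q_\eta\|_F^2\le f(Q)-f^*+\eta\|Q\|_F^2 .
\]
Letting $\eta\to0$ and then $f(Q)\to f^*$ shows that
$\eta\|Q_\eta\|_F^2\to0$.

Define $u_e$ and $M$ from $Q_\eta$. Let $H$ be symmetric with trace
zero. Differentiating the objective along $\exp(sH)Q_\eta$ at $s=0$
gives $\tr\big(H(M+\eta Q_\eta Q_\eta^{\sf T})\big)=0$. Since $H$ is
arbitrary, $M+\eta Q_\eta Q_\eta^{\sf T}=\lambda I$ for some $\lambda$.
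As $\tr M=d$, we have $\lambda=1+\eta\|Q_\eta\|_F^2/d$. Thus
$M\preceq\lambda I\preceq(1+\gamma)I$ for small enough $\eta$.
\end{proof}

Call a subspace $W\subseteq\RR^U$ {\em spread} if, for every
$U'\subseteq U$, the vectors of $W$ supported in $U'$ form a space of
dimension at most $|U'|/R$.

\begin{lemma}\label{sample}
If $U\subseteq E$, $W\subseteq\RR^U$ is spread, and $S$ is a $K$-sample,
then
\[
\Ex\,\dim\{z\in W : z_e=0\text{ for all }e\in S\cap U\}\le\frac{\dim W}{K}.
\]
\end{lemma}

\begin{proof}
We may assume $d=\dim W\ge1$. Choose vectors $v_e\in\RR^d$ so that
$y\mapsto(\langle v_e,y\rangle)_{e\in U}$ is an isomorphism from $\RR^d$
onto $W$. The vectors of $W$ that vanish on a set $A\subseteq U$ form a
space of dimension $d-\rank\{v_e:e\in A\}$. They are supported in
$U\setminus A$, so spreadness gives the condition of
Theorem~\ref{packing}. Let $B\subseteq U$ index a disjoint union of $R$
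bases. Fix $\gamma>0$, take $u_e$ and $M$ from Lemma~\ref{iso}, and put
\[
X=\frac KR\sum_{e\in S\cap B}u_eu_e^{\sf T}.
\]
The dimension in the statement is at most $d-\rank X$. This is at most
$\|X-I\|_F^2$, because each zero eigenvalue of $X$ contributes $1$ to
that quantity.

Since $|B|=Rd$, we have $\Ex\tr X=d$. Also
$\tr M^2\le(1+\gamma)\tr M=(1+\gamma)d$. Therefore
\begin{align*}
\Ex\tr X^2
&=\frac{K^2}{R^2}\sum_{e,f\in B}\Pr[e,f\in S]\,\langle u_e,u_f\rangle^2\\
&\le\frac KR\,d+\Big(1+\frac1{2K}\Big)\tr M^2
\ \le\ \frac d{2K}+\Big(1+\frac1{2K}\Big)(1+\gamma)d .
\end{align*}
It follows that $\Ex\|X-I\|_F^2=\Ex\tr X^2-d\le d/K+2\gamma d$. The
expectation in the statement does not depend on $\gamma$, so we may let
$\gamma\to0$.
\end{proof}

\subsection*{The generator}

The generator has parameters $b$, $K$ and an even integer $T\ge2$. Put
$g=\lceil bR\rceil$, and let $\pi$ be the least prime greater than $m$,
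so that $\pi\le2m$.

The seed consists of $T$ independent $K$-samples $S_1,\dots,S_T$. For
$0\le t\le T$, the {\em counter} of $e$ at time $t$ is
\[
c_t(e)=|\{s : 1\le s\le t,\ e\in S_s\}|.
\]
For $0\le t<T$, $0\le i\le t$ and $0\le j<g$, define
\[
w_{t,i,j}(e)=
\begin{cases}
e^j\bmod\pi & \text{if } c_t(e)=i,\\
0&\text{otherwise.}
\end{cases}
\]
The generator lists these functions in lexicographic order of $(t,i,j)$.
We call the functions with first index $t$ {\em round $t$}.

\begin{theorem}\label{main}
For every $b$-tame polytope $P\subseteq\RR^E$, this list isolates $P$
with probability at least $1-2m(4/K)^{T/2}$.
\end{theorem}

\begin{proof}
For $0\le t<T$, let $F_t$ be the face reached at the end of round $t$,
and let $F_T=F_{T-1}$. Both $F_t$ and $c_t$ are determined by
$S_1,\dots,S_t$. For integers $i\ge-1$, define
\[
L_t(i)=\{z\in L(F_t): c_t(e)\le i\text{ for all }e\in\supp z\},
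\qquad D_t(i)=\dim L_t(i).
\]
In particular $D_t(-1)=0$. The main step is to show that, for $t<T$ and
$i\ge0$,
\begin{equation}\label{eq:rec}
\Ex\,[\,D_{t+1}(i)\mid S_1,\dots,S_t\,]\le D_t(i-1)+\frac{D_t(i)}K .
\end{equation}

Fix $S_1,\dots,S_t$. Let $U=\{e:c_t(e)=i\}$, and let $W$ be the
projection of $L_t(i)$ onto $\RR^U$. Then $W$ is a minor of $L(F_t)$,
and the kernel of the projection is $L_t(i-1)$.

{\em Every nonzero vector of $W$ has more than $g$ nonzero entries.} If
$i>t$, then $U$ is empty and there is nothing to prove. Otherwise, by
\eqref{eq:face}, $L(F_t)$ is orthogonal to each $w_{t,i,j}$. These
functions vanish outside $U$, so every $z\in W$ satisfies
\[
\sum_{e\in U}z_e\,(e^j\bmod\pi)=0\qquad(0\le j<g).
\]
Suppose that $z$ has exactly $k$ nonzero entries, where $1\le k\le g$.
On these entries, the first $k$ equations have an integer coefficient
matrix that is a nonsingular Vandermonde matrix modulo $\pi$. This
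matrix is then nonsingular over $\RR$, which is a contradiction.

{\em The space $W$ is spread.} For $U'\subseteq U$, the vectors of $W$
supported in $U'$ form a minor of $L(F_t)$ in $\RR^{U'}$. If this minor
is nonzero, its distance exceeds $g\ge bR$. By tameness its dimension is
at most $|U'|/R$.

Now take $z\in L_{t+1}(i)$. Faces only shrink and counters only grow, so
$z\in L_t(i)$. Every $e\in S_{t+1}\cap U$ has $c_{t+1}(e)=i+1$, so $z$
vanishes on $S_{t+1}\cap U$. Hence
\[
D_{t+1}(i)\le D_t(i-1)+
\dim\{z\in W: z\text{ vanishes on }S_{t+1}\cap U\}.
\]
The sample $S_{t+1}$ is independent of $S_1,\dots,S_t$, and
$\dim W\le D_t(i)$. So Lemma~\ref{sample} gives \eqref{eq:rec}.

Next we claim that, for $0\le t\le T$ and $i\ge-1$,
\begin{equation}\label{eq:sol}
\Ex\,D_t(i)\le m\,2^t K^{\,i-t}.
\end{equation}
This is clear when $i=-1$, and when $t=0$ and $i\ge0$. For the inductive
step, \eqref{eq:rec} gives
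\[
\Ex\,D_{t+1}(i)\le m2^tK^{\,i-1-t}+\frac1K\,m2^tK^{\,i-t}
=m\,2^{t+1}K^{\,i-(t+1)}.
\]

By \eqref{eq:sol} and Markov's inequality, $D_T(T/2)\ne0$ with
probability at most $m2^TK^{-T/2}$. Each element lies in each sample
with probability $1/K$, independently for different samples. So the
probability that some counter $c_T(e)$ exceeds $T/2$ is at most
$m\binom{T}{T/2}K^{-T/2}\le m2^TK^{-T/2}$. If neither event occurs, then
$L(F_T)=L_T(T/2)=0$, and $F_T$ is a vertex.
\end{proof}

It remains to choose the parameters and merge the list into one
function.

\begin{theorem}\label{generator}
Fix $c,\delta>0$. There is a logspace generator that takes $1^m$, a
positive integer $b\le m^{O(1)}$, and $O(\log m)$ random bits, and
outputs nonnegative integer weights $w(e)$ of $O(b\log^{3+\delta}m)$
bits each. For every $b$-tame polytope $P$ with vertices in
$\{0,\frac12,1\}^E$, the function $w$ has a unique minimizer on $P$ with
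probability at least $1-m^{-c}$.
\end{theorem}

\begin{proof}
We may assume that $c$ and $1/\delta$ are integers. Let $K$ be the least
power of two that is at least $\max\{16,\lceil\log m\rceil^{\delta/2}\}$,
and let $T=4\lceil\log(2m^{c+1})/\log K\rceil$. Since $4/K\le K^{-1/2}$,
the failure probability in Theorem~\ref{main} is at most
$2mK^{-T/4}\le m^{-c}$. Since $\log K=\Theta(\log\log m)$,
Lemma~\ref{hash} shows that the seed has length
$T\cdot O(\log K+\log\log m)=O(\log m)$.

Write the list as $w_1,\dots,w_n$, where
$n\le T^2g=O(b\log^{2+\delta}m)$. Let $N$ be the least power of two
greater than $2m\pi$, and put
\[
w=\sum_{k=1}^nN^{\,n-k}w_k .
\]
For a vertex $x$, each number $2w_k\cdot x$ is an integer in $[0,N)$.
These numbers are therefore the base-$N$ digits of $2w\cdot x$. So
minimizing $w$ is the same as minimizing the functions of the list in
order. Each $w(e)$ has at most $n\log N=O(b\log^{3+\delta}m)$ bits.

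The binary expansion of $w(e)$ is the concatenation of the values
$w_k(e)$, each padded to $\log N$ bits. One such value is found by
recomputing a counter from the seed and evaluating $e^j\bmod\pi$. This
takes space $O(\log m)$.
\end{proof}

\section{Matchings, Flows and Matroids Are Tame}\label{sec:tame}

We give two sufficient conditions for tameness. The first has an
elementary proof by ball growing \cite{Awe85}, and it allows arbitrary
real coefficients.

\begin{theorem}\label{two}
Suppose that, for every face $F$ of $P$, the space $L(F)$ is the kernel
of a real matrix with at most two nonzero entries in each column. Then
$P$ is $(11\log m)$-tame.
\end{theorem}

\begin{proof}
Minors of such kernels have the same form. To force a coordinate to be
zero and drop it, delete its column. To project a coordinate away,
delete its column if that column is zero. Otherwise choose a row in
which the column is nonzero, use this row to clear the column's other
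nonzero entry if it has one, and delete the row and the column. At most
two rows have been merged into one, so every column still has at most
two nonzero entries.

So let $W=\ker A\subseteq\RR^U$ be a nonzero minor, with $A$ of this
form. If $\dist W\le11\log m$, the required inequality follows from
$\dim W\le|U|$. Otherwise put $a=\dist W/(11\log m)>1$. We must show
that $\dim W\le|U|/a$.

The matrix $A$ has no zero column, since $\dist W>1$. Form a multigraph
whose vertices are the rows of $A$. Each column is an edge joining the
rows in which it is nonzero, or a loop if there is only one such row.
Choose a vertex, and take the smallest ball around it for which the
number of edges leaving the ball is at most $1/a$ times the number of
edges inside it. Mark the leaving edges, remove the ball with all its
incident edges, and repeat until no vertex is left. At most $|U|/a$
edges are marked.

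A chosen ball of radius $\rho\ge1$ contains at least $(1+1/a)^{\rho-1}$
edges, because all smaller radii failed the test. As $(1+1/a)^a\ge2$,
every radius satisfies $\rho\le1+a\log m$. In particular,
\[
4\rho+2\le10a\log m<\dist W .
\]

Fix a breadth-first tree in each ball. Suppose that some ball contains
two non-tree edges. Together with the tree paths from their endpoints to
the center, they form a subgraph with at most $4\rho+2$ edges and with
more edges than vertices. The corresponding columns are linearly
dependent, which contradicts the bound on $\dist W$. So each ball is a
tree with at most one extra edge.

Let $z\in W$ vanish on the marked edges. Its restriction to the edges of
any one ball also lies in $W$. No row can meet the support of this
restriction in exactly one column. Removing leaves repeatedly, we see
that the restriction is zero or is supported on the unique cycle of the
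ball. That cycle has at most $2\rho+1<\dist W$ edges, so the restriction
is zero. Hence $z=0$, and $\dim W$ is at most the number of marked
edges.
\end{proof}

A polytope has {\em totally unimodular faces} if every $L(F)$ is the
kernel of a totally unimodular matrix. For these polytopes we use a
counting theorem of Gurjar, Thierauf and Vishnoi.

\begin{theorem}[\cite{GTV21}]\label{count}
There is a constant $c_0\ge1$ with the following property. Let $A$ be a
totally unimodular matrix with at most $m$ columns, and let $\lambda$ be
the least $\ell_1$-norm of a nonzero integer vector in $\ker A$. Then
$\ker A$ contains at most $c_0m^5$ integer vectors of $\ell_1$-norm less
than $3\lambda/2$.
\end{theorem}

\begin{theorem}\label{tu}
Every polytope in $\RR^E$ with totally unimodular faces is
$O(\log m)$-tame.
\end{theorem}

\begin{proof}
Pivoting and deleting rows or columns preserve total unimodularity
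\cite{Sch86}. So every minor $W\subseteq\RR^U$ of a space $L(F)$ is the
kernel of a totally unimodular matrix. By Cramer's rule, each nonzero
vector of minimal support in $W$ is a multiple of a $\{0,\pm1\}$ vector.
Hence, if $W\ne0$, the number $\lambda$ in Theorem~\ref{count} equals
$\dist W$.

There are thus at most $c_0m^5$ minimal supports of size less than
$3\lambda/2$, and each has at least $\lambda$ elements. Choose
$\lfloor(|U|/\lambda)\ln(c_0m^5)\rfloor+1$ coordinates independently and
uniformly from $U$. With positive probability they meet all these
supports. Fix such a choice, and force the chosen coordinates to be
zero. Since $\lambda\le|U|$, the dimension drops by
$O(|U|\log m/\lambda)$. The resulting minor is zero or has distance at
least $3\lambda/2$.

Repeat this until the space is zero. The bounds on the drops form a
geometric series, so $\dim W=O(|U|\log m/\dist W)$.
\end{proof}

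We can now prove Results 1 and 2.

\begin{corollary}\label{apps}
Fix $c,\delta>0$. There is one logspace generator, with seed length
$O(\log m)$ and weights of $O(\log^{4+\delta}m)$ bits, that gives each
nonempty set of the following kinds a unique element of minimum weight
with probability at least $1-m^{-c}$:
\begin{enumerate}
\item the perfect matchings of a bipartite graph with edge set $E$;
\item the $0/1$ flows, with prescribed integer demands, in a directed
  graph with edge set $E$;
\item the fractional perfect matchings of a graph with edge set $E$;
\item the common bases of two matroids on $E$;
\item the vertices of a $0/1$ polytope in $\RR^E$ with totally
  unimodular faces.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first three cases the convex hull is $\{x\in[0,1]^E:Ax=h\}$,
where $A$ is a signed or unsigned incidence matrix. Its vertices are
integral in the first two cases and half-integral in the third
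\cite{Sch03}. The space $L(F)$ is defined by $Az=0$ together with
$z_e=0$ for the coordinates $e$ that are fixed to $0$ or $1$ on $F$. For
each such $e$, clear its column and give it a new row of its own. Every
column of the resulting matrix has at most two nonzero entries, so
Theorem~\ref{two} applies.

For common bases, the affine hull of a face is defined by equations
$x_e=0$ and by tight rank constraints along two chains of sets, one for
each matroid \cite{Sch03,GT17}. Subtracting consecutive equations in a
chain makes their supports disjoint. The equations $x_e=0$ are treated
as above, so Theorem~\ref{two} applies again. The last case is
Theorem~\ref{tu}.

In all five cases we may therefore use Theorem~\ref{generator} with the
same $b=O(\log m)$.
\end{proof}

A face of a $b$-tame polytope is $b$-tame. So these weights also break
ties among the optimal solutions of any fixed linear objective.

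Since there are only polynomially many seeds, a deterministic logspace
machine can try them all. Write $\opt(w)=\min_{x\in P}w\cdot x$.

\begin{corollary}
For a $0/1$ polytope $P$ in Corollary~\ref{apps}, a vertex can be found
in deterministic logspace from polynomially many nonadaptive queries to
$\opt$. The queries have weights of $O(\log^{4+\delta}m)$ bits and
depend only on $m$.
\end{corollary}

\begin{proof}
Let $1_e$ be the indicator of $e$. For every seed, with weight function
$w$, query $\opt(2w)$ and all the values $\opt(2w\pm1_e)$. Since $w$ is
integral, $\opt(2w+1_e)-\opt(2w)$ is the least value of $x_e$ among the
minimizers of $w$, and $\opt(2w)-\opt(2w-1_e)$ is the greatest. Find the
first seed for which these two numbers agree for every $e$, and output
them. Such a seed exists by Corollary~\ref{apps}.
\end{proof}

\section{A Logarithmic Seed Is Necessary}

The single weight function $w(e)=2^e$ isolates every $0/1$ polytope. A
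pigeonhole argument, of the kind used in \cite{CRS95}, shows that
substantially shorter weights require polynomially many functions.

\begin{theorem}
Let $\mathcal W$ be a family of functions from $E$ to
$\{0,\dots,2^B-1\}$. Suppose that every $0/1$ polytope in $\RR^E$ with
totally unimodular faces is isolated by some member of $\mathcal W$.
Then $|\mathcal W|\ge m/(B+\log m)$.
\end{theorem}

\begin{proof}
For $x\in\{0,1\}^E$, the tuple $(w\cdot x)_{w\in\mathcal W}$ takes at
most $(m2^B)^{|\mathcal W|}$ values. If the bound fails, this number is
less than $2^m$. Then two distinct points $x,y\in\{0,1\}^E$ have equal
weight under every member of $\mathcal W$, and no member isolates the
segment joining them.

This segment has totally unimodular faces. At its endpoints, $L(F)$ is
the kernel of the identity matrix. For the whole segment, $L(F)$ is
spanned by the $\{0,\pm1\}$ vector $x-y$. After negating some
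coordinates, this line is defined by equations $z_e=0$ and by equations
$z_e=z_f$ along a path. Such a system is totally unimodular.
\end{proof}

For $B\le m^{1-\epsilon}$, with $0<\epsilon<1$ fixed, the seed therefore
has length at least $\epsilon\log m-O(1)$. This proves Result 3.

\end{document}
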